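\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\sA}{{\mathcal A}}
\newcommand{\sB}{{\mathcal B}}
\newcommand{\sN}{{\mathcal N}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\bL}{{\mathbb L}}
\newcommand{\V}{{\mathbb V}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\bD}{{\mathbf D}}
\newcommand{\Fb}{\overline{\mathbb F}_p}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}

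\begin{document}
\title{Algebraic cobordism of acyclic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be an odd prime. We construct a locally finite group whose
reduced $p$-local homology and complex bordism vanish, but whose \'etale
classifying space over $\C$ has non-zero reduced motive with
$\F_p$-coefficients. In particular, this space is not acyclic for
$p$-local algebraic cobordism.

The group is a limit of finite solvable groups $G$ with no mod $p$
cohomology in longer and longer ranges of degrees. For each of them, a
linear quotient of $G$ carries a non-trivial zero-cycle over the function
field of a fixed abelian surface. The underlying $G$-torsor is trivial for
every cohomology theory and for every cohomological invariant. We detect it
by a reciprocity law for $p$-adic logarithmic forms.
\end{abstract}
\maketitle

\section{Introduction}
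Let $G$ be a linear algebraic group over $\C$. Totaro \cite{Totaro1} and
Morel--Voevodsky \cite{MV} approximated the classifying space $BG$ by smooth
varieties, and Deshpande \cite{DD} and Krishna \cite{Krishna} used these
approximations to extend the algebraic cobordism of Levine and Morel
\cite{LM} to group actions. Krishna constructed a realization map
$\Omega^*(BG) \to MU^*(BG)$ and showed that it is a rational isomorphism for
connected groups. His paper ends with Totaro's conjecture that
$CH^*(BG) \to MU^*(BG) \widehat{\otimes}_{\bL} \Z$ is an isomorphism at every
prime where $MU^*(BG)$ is even. Behind both statements lies the expectation
that the algebraic cycles on $BG$ are governed by its topology.

The cycles on $BG$ are known to be complicated even for finite groups.
Saltman \cite{Saltman}, Bogomolov \cite{Bogomolov}, Peyre \cite{Peyre} and
Hoshi--Kang--Yamasaki \cite{HKY} found linear quotients which are not stably
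rational. Totaro \cite{Totaro2} deduced that the Chow ring of $BG$ can grow
under field extensions. In these examples, however, the obstruction is
itself a class in the cohomology of $G$. They leave room for the weakest form
of the above expectation, namely that cycles on a classifying space are
trivial where its topology is trivial.

Our aim is to disprove this. Fix an odd prime $p$. The first main result,
Theorem~\ref{thm:finite}, gives an abelian surface $A$ with the following
property. For every $N \ge 2$ there is a finite solvable group $G$ such that
\[
H^n(G, \F_p) = 0 \ \ {\rm for} \ 0 < n \le N,
\]
and such that a smooth projective model $X$ of a faithful linear quotient
$\V/G$ carries a cycle of degree zero which is non-zero in
\[
\Omega_0(X_{\C(A)})/p = CH_0(X_{\C(A)})/p.
\]
The cycle comes from a $G$-cover of an open subset of $A$. The classifying
map of this cover is stably null-homotopic. Every normalized cohomological
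invariant of $G$ vanishes on it, whether or not the invariant comes from the
cohomology of $G$.

The surface does not depend on $N$, and this allows us to pass to a limit.
The second main result, Theorem~\ref{thm:acyclic}, gives a locally finite
group $\Gamma$ for which
\[
MU_{(p)} \wedge B\Gamma = 0 \ \ \ {\rm and} \ \ \
MGL_{(p)} \wedge B_{\text{\'et}}\Gamma \neq 0.
\]
Thus even the complete vanishing of the reduced $p$-local homology of a
classifying space does not force the vanishing of its reduced motive.

The proofs need an invariant of zero-cycles which does not factor through
cohomology. We construct it in Sections~\ref{section:forms}--\ref{section:rec}.
Let $P$ be a group of class two and exponent $p$. A $P$-torsor over a
$p$-adically valued field gives logarithmic $2$-forms, well defined modulo
$p$. Their leading terms span planes which are isotropic for the commutator
of $P$. Given an isolated isotropic plane $W$, we retain the form when the
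leading plane is $W$ and discard it otherwise. Theorem~\ref{thm:rec} says that
this truncated form still satisfies a reciprocity law on curves.

In Section~\ref{section:comp}, we find groups $P$ with an action of
$\F_q^\times$ which has a free orbit of isolated planes, but fixes no
cohomology class of low positive degree. The sum of the invariants over this
orbit survives on $G = P \rtimes \F_q^\times$. We evaluate it on the square
of an elliptic curve with complex multiplication. The main results are
deduced in Section~\ref{section:main}.

Several ideas come from earlier work. The relation between isotropic planes
and Noether's problem is due to Bogomolov \cite{Bogomolov}. The weight count
in Proposition~\ref{prop:weights} is Quillen's \cite[\S 11]{Quillen}.
Differential forms in residue characteristic $p$ were used as obstructions to
rationality by Koll\'ar \cite{Kollar} and Totaro \cite{Totaro3}, and were
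related to Noether's problem by Ambrosi and Valloni \cite{AV}. They detect
mod $p$ \'etale classes in the work of Bloch--Esnault \cite{BE},
Bright--Newton \cite{BN} and Farb--Kisin--Wolfson \cite{FKW}. Treating the
components of a degeneration separately is the idea of the obstruction of
Pavic and Schreieder \cite{PS}. For general varieties, Ottem \cite{Ottem}
recently found a non-zero idempotent correspondence which is homologically
trivial. To our knowledge, the reciprocity law for a single plane and its
consequences for classifying spaces are new.

We do not settle Totaro's conjecture for algebraic groups with even
cobordism. Remark~\ref{remk:open} explains what is missing.

\section{Recollection of classifying spaces and zero-cycles}
\label{section:recall}
In this section, we express the zero-cycles on a linear quotient in terms
of torsors.
\\

\noindent
{\bf Notations.} Throughout, $p$ is an odd prime. We fix a field isomorphism
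$\C \cong \C_p$. It gives a complete non-archimedean absolute value on $\C$,
with valuation ring $\sO$ and residue field $\Fb$. The ring $\sO/p$ is
canonically an $\Fb$-algebra. A {\sl valued field} is an extension $L$ of
$\C$ with a real non-archimedean absolute value extending this one. Its
valuation ring is denoted by $\sO_L$. Singular cohomology and complex
cobordism refer to the usual topology of $\C$.

We fix a primitive $p$-th root of unity and identify $H^1(L, \F_p)$ with
$L^\times/p$. We write $K_n(L)$ for Milnor $K$-theory. The residue at a
discrete valuation with uniformizer $t$ is normalized by
$\partial\{u_1, \ldots, u_n, t\} = \{\ov{u}_1, \ldots, \ov{u}_n\}$ for units
$u_i$. A {\sl curve} is smooth, projective and connected.

\subsection{Linear quotients}
Let $G$ be a finite group and let $\V$ be a faithful complex representation.
Let $U$ be the quotient by $G$ of the open subset of $\V$ where the action is
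free, and let $X$ be a smooth projective compactification of $U$. A point
$u \in U(F)$ determines a $G$-torsor $\tau_u$ over $F$. Every $G$-torsor over
a field $F \supset \C$ is of this form \cite[Part~I, \S 5]{GMS}.

The ring $\Omega^*(BG_F)$ is defined in each degree as an inverse limit of
the groups $\Omega^*(U_F)$ over larger and larger representations
\cite[Sections~4 and 6]{Krishna}. We need only that the natural maps
\begin{equation}\label{eqn:surj}
\Omega^*(BG_F) \to CH^*(BG_F) \to CH^*(U_F)
\end{equation}
are surjective \cite[Section~7]{Krishna}, and that $\Omega_0 = CH_0$
\cite[Lemma~4.5.10]{LM}. We do not use the localization sequence for
equivariant cobordism, whose status is discussed in \cite{KR}.

\subsection{Bordism of torsors}
Let $\Gamma$ be a locally finite group. A $\Gamma$-torsor over a field is a
conjugacy class of homomorphisms, with open kernel, from its absolute Galois
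group to $\Gamma$.

\begin{defn}\label{defn:B}
For a field $F \supset \C$, let $\sB_F(\Gamma)$ be the abelian group generated
by symbols $[F', \tau]$, where $F'/F$ is finite and $\tau$ is a
$\Gamma$-torsor over $F'$, with the following relations. \\
$(i)$ $[F'', \tau_{F''}] = [F'':F'] \cdot [F', \tau]$ for every finite
extension $F''/F'$. \\
$(ii)$ Let $C$ be a curve over $F$, let $f \in F(C)^\times$, and let $\tau$ be
a torsor over $F(C)$ which is unramified at the zeros and poles of $f$. Then
\[
\sum_x v_x(f) \, [F(x), \tau(x)] = 0.
\]
\end{defn}

This group is covariant in $\Gamma$ and commutes with filtered colimits.
Extension of scalars gives a homomorphism $\sB_F(\Gamma) \to \sB_E(\Gamma)$
for every extension $E/F$. We write $[\tau] = [F, \tau]$, and $[1]$ for the
class of the trivial torsor over $F$.

\begin{lem}\label{lem:CH}
For $G$ finite, there is a homomorphism $CH_0(X_F) \to \sB_F(G)$ which takes
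a closed point $u$ of $U_F$ to $[F(u), \tau_u]$.
\end{lem}
\begin{proof}
On a smooth projective variety, Bloch's cycle complex is quasi-isomorphic to
the subcomplex of cycles in good position with respect to a given finite set
of subvarieties (\cite{Bloch}, \cite[Part~I, II.3.5]{Levine}). We apply this
to the components of $X_F - U_F$. It follows that $CH_0(X_F)$ is generated by
the closed points of $U_F$. The relations are the boundaries of integral
one-dimensional subschemes of $X_F \times \A^1$ which meet $U_F \times \A^1$,
and whose fibers over $0$ and $1$ are finite and lie in $U_F$.

Let $C$ be the curve birational to such a subscheme, and let $t$ be the
coordinate on $\A^1$. The boundary is, up to sign, the push-forward of the
divisor of $t/(t-1)$ on $C$. The pull-back of the torsor on $U$ is unramified
along this divisor. Relations $(i)$ and $(ii)$ show that the boundary maps to
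zero.
\end{proof}

\begin{lem}\label{lem:transfer}
Let $G = P \rtimes H$ be a finite group. There is a homomorphism
$\sB_F(G) \to \sB_F(P)$ which takes the class of the torsor induced from a
$P$-torsor $\tau$ over $F$ to $\sum_{h \in H} [{}^h\tau]$.
\end{lem}
\begin{proof}
Regard a $G$-torsor over $F'$ as a finite \'etale scheme $T$. Write
$T/P = \coprod_j \Spec(F_j)$, and let $\tau_j$ be the restriction to $F_j$ of
the $P$-torsor $T \to T/P$. We send $[F', T]$ to $\sum_j [F_j, \tau_j]$. This
respects relation $(i)$. In relation $(ii)$, the scheme $T/P$ defines curves
$C_j \to C$ which are \'etale over the zeros and poles of $f$. The image of
the relation is the sum of the relations given by $f$ on the $C_j$. If $T$ is
induced from $\tau$, then $T/P$ consists of $|H|$ rational points, which carry
the conjugates of $\tau$.
\end{proof}

\section{Logarithmic forms on valued fields}\label{section:forms}
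In this section, we bound traces and sums of residues of differential forms.
Since the letter $\Omega$ is taken, we write $\sA^n(L)$ for the K\"ahler
$n$-forms of $L$ over $\C$. There is a homomorphism
$\dlog : K_n(L) \to \sA^n(L)$ whose image spans $\sA^n(L)$ over $L$.

For a valued field $L$, let $\sA^n(L)^+$ be the $\sO_L$-span of this image.
Put
\[
\|\omega\| = \inf \Big\{ \max_i |g_i| \ : \
\omega = \sum_i g_i \dlog \sigma_i, \ g_i \in L, \ \sigma_i \in K_n(L) \Big\}.
\]
This is the K\"ahler seminorm studied by Temkin \cite{Temkin}. It is
ultrametric, and $\|\omega \wedge \omega'\| \le \|\omega\| \, \|\omega'\|$.

All derivations are $\C$-linear, and they are extended to finite field
extensions without change of notation. We call a derivation $D$ of $L$
{\sl integral} if $|Dg| \le |g|$ for all $g$. For a tuple
$\bD = (D_1, \ldots, D_n)$, let $\langle \omega, \bD \rangle \in L$ be the
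value of $\omega \in \sA^n(L)$ on $\bD$. If the $D_j$ are integral, then
\begin{equation}\label{eqn:eval}
|\langle \omega, \bD \rangle| \le \|\omega\|.
\end{equation}
An integral derivation extends by continuity to an integral derivation of the
completion. If $L(t)$ has the Gauss norm of some radius, then the extension
of $D$ which kills $t$ is integral, and so is $t \, \partial/\partial t$.

\subsection{Residues}
Let $E \supset \C$ be a field with derivations $\bD = (D_1, \ldots, D_n)$, and
let $C$ be a curve over $E$ with function field $L$. Choose $t \in L$
transcendental over $E$, and let $\bD^t$ be the extension of $\bD$ to $L$
which kills $t$. To $\omega \in \sA^{n+1}(L)$ we attach the rational
differential
\[
c(\omega) = \langle \omega, (\bD^t, \partial/\partial t) \rangle \, dt
\]
on $C$ over $E$. It does not depend on $t$, because two extensions of $D_j$
differ by a multiple of $\partial/\partial t$. For a closed point $x$, we
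write $\res_x$ for the residue followed by the trace from $E(x)$ to $E$.

\begin{lem}\label{lem:res}
For $\sigma \in K_{n+1}(L)$, one has
\[
\res_x c(\dlog \sigma) =
\Tr_{E(x)/E} \langle \dlog \partial_x \sigma, \bD \rangle.
\]
If $\sigma$ is a symbol of units at $x$, then $c(\dlog \sigma)$ is regular
at $x$.
\end{lem}
\begin{proof}
Take for $t$ a uniformizer at $x$. Then $t$ is \'etale at $x$, so $\bD^t$ and
$\partial/\partial t$ preserve $\sO_{C,x}$, and $\bD^t$ induces $\bD$ on
$E(x)$. Both assertions are now clear for the symbols
$\{u_1, \ldots, u_{n+1}\}$ and $\{u_1, \ldots, u_n, t\}$ with $u_i$ units.
These generate $K_{n+1}(L)$.
\end{proof}

\subsection{Two estimates}
\begin{prop}\label{prop:trace}
Let $L_0$ be a valued field with integral derivations
$\bD = (D_1, \ldots, D_n)$, and let $L/L_0$ be a finite extension. For
$\omega \in \sA^n(L)$, one has
\[
|\Tr_{L/L_0} \langle \omega, \bD \rangle| \le \max_y \|\omega\|_y,
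\]
where $y$ runs over the extensions of the absolute value to $L$.
\end{prop}
\begin{proof}
We first show that
\begin{equation}\label{eqn:symbol}
|\Tr_{L/L_0} \langle \dlog \sigma, \bD \rangle| \le 1 \ \ \
{\rm for} \ \sigma \in K_n(L).
\end{equation}
Write $L$ as the residue field of a closed point $x$ of $\A^1_{L_0}$. By
Milnor's exact sequence \cite[Theorem~2.3]{Milnor}, there is
$\wt{\sigma} \in K_{n+1}(L_0(t))$ with residue $\sigma$ at $x$ and residue
zero at the other closed points of $\A^1$. By Lemma~\ref{lem:res} and the
residue theorem, the trace in \eqref{eqn:symbol} equals
$-\langle \dlog \partial_\infty \wt{\sigma}, \bD \rangle$. Now apply
\eqref{eqn:eval}.

For a general form, the trace is the sum of the traces on the completions.
We may therefore assume that $L_0$ is complete and that
$\omega = g \dlog \sigma$, with $g \in L^\times$ and $\sigma$ a symbol. We must
bound the trace by $|g|$.

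Put $b = \langle \dlog \sigma, \bD \rangle$. Give $L_0(\lambda)$ the Gauss
norm of a radius $s < |g|^{-1}$. We apply \eqref{eqn:symbol} to the extension
$L(\lambda)/L_0(\lambda)$, the symbol $\{\sigma, 1 + \lambda g\}$ and the
derivations $(\bD, \lambda \, \partial/\partial\lambda)$. It says that
\[
\Tr \left( \frac{\lambda g b}{1 + \lambda g} \right) =
\lambda \Tr(gb) - \lambda^2 \Tr(g^2 b) + \cdots
\]
has Gauss norm at most one. All conjugates of $g$ have absolute value $|g|$,
so the series converges on the closed disc of radius $s$. Hence
$s \, |\Tr(gb)| \le 1$. We conclude by letting $s$ tend to $|g|^{-1}$.
\end{proof}

\begin{cor}\label{cor:disc}
Let $E$ be a complete valued field with integral derivations $D_1, D_2$. Let
$C$ be a curve over $E$, let $\phi \in E(C)$ be transcendental over $E$, and
let $\omega \in \sA^3(E(C))$. Let $s > 0$ be such that $|\phi(x)| \neq s$ at
every pole $x$ of $c(\omega)$. Then
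\[
\Big| \sum_{|\phi(x)| < s} \res_x c(\omega) \Big| \le \max_y \|\omega\|_y,
\]
where $y$ runs over the extensions to $E(C)$ of the Gauss norm of radius $s$
on $E(\phi)$.
\end{cor}
\begin{proof}
The trace of $c(\omega)$ to $E(\phi)$ is $g \, d\phi/\phi$, where
\[
g = \Tr \langle \omega,
(D_1^\phi, D_2^\phi, \phi \, \partial/\partial\phi) \rangle.
\]
Residues commute with traces \cite{Tate}. So the sum in question is the sum of
the residues of $g \, d\phi/\phi$ in the disc $|\phi| < s$. By partial
fractions, this is the constant term of the Laurent expansion of $g$ on the
circle $|\phi| = s$. It is bounded by the Gauss norm of $g$, and
Proposition~\ref{prop:trace} applies.
\end{proof}

\section{Torsors under groups of class two}\label{section:class2}
Let $V$ be a finite dimensional $\F_p$-vector space and let
$M \subset \bigwedge^2 V$ be a subspace. Let $P(V,M)$ be the set
$V \times (\bigwedge^2 V/M)$ with the group law
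\[
(v,z)(v',z') = \left(v + v', \ z + z' + \tfrac{1}{2} \, v \wedge v'\right).
\]
This central extension of $V$ is functorial in the pair $(V,M)$. In this
section, we attach an invariant to its torsors over valued fields.

\subsection{Admissible classes}
Fix a basis $\epsilon_1, \ldots, \epsilon_d$ of $V$. A $V$-torsor over
$L \supset \C$ is an element $a = \sum_i \epsilon_i \otimes a_i$ of
$V \otimes L^\times/p$. We call the elements $a_i \in L^\times$
{\sl representatives} of $a$. We say that $a$ is {\sl admissible} if
\[
\sum_{i<j} (\epsilon_i \wedge \epsilon_j) \otimes \{a_i, a_j\}
\ \in \ M \otimes K_2(L)/p.
\]

\begin{lem}\label{lem:lift}
A $V$-torsor lifts to $P(V,M)$ if and only if it is admissible.
\end{lem}
\begin{proof}
The obstruction to lifting is the image of
$\sum_{i<j} (\epsilon_i \wedge \epsilon_j) \otimes (a_i) \cup (a_j)$ in
$(\bigwedge^2 V/M) \otimes H^2(L, \F_p)$. One has
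$K_2(L)/p \cong H^2(L, \F_p)$ by the Merkurjev--Suslin theorem \cite{MS}.
\end{proof}

\begin{defn}\label{defn:isolated}
A two-dimensional subspace $W \subset V_{\Fb}$ is an {\sl isolated plane} if
the following hold for every field $\kappa \supset \Fb$. \\
$(W0)$ $\bigwedge^2 W \subset M_{\Fb}$ and $W \cap V = 0$. \\
$(W1)$ If $0 \neq w \in W_\kappa$, $v \in V_\kappa$ and
$w \wedge v \in M_\kappa$, then $v \in W_\kappa$. \\
$(W2)$ If $w_1, w_2$ is a basis of $W_\kappa$ and $x_1, x_2 \in V_\kappa$
satisfy $x_1 \wedge w_2 + w_1 \wedge x_2 \in M_\kappa$, then
$x_1, x_2 \in W_\kappa$.
\end{defn}

Condition $(W2)$ says that $W$ is a reduced isolated point of the
intersection of the Grassmannian with $\mathbb{P}(M)$.

We fix an isolated plane $W$ until the end of Section~\ref{section:rec}. We
also denote by $\epsilon_i$ the standard basis of $\Z^d \subset \sO^d$, so that
$\sO^d/p = V \otimes \sO/p$. Choose a basis $e_1, \ldots, e_d$ of $\sO^d$ such
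that $e_1, e_2$ reduce modulo $p$ to a basis of $W$. Given representatives of
$a$, define forms $\xi_j$ and $\xi_{ij} = \xi_i \wedge \xi_j$ by
\[
\xi = \sum_i \epsilon_i \otimes \dlog a_i = \sum_j e_j \otimes \xi_j,
\]
and put
\[
\pi = \sum_{i<j} (\epsilon_i \wedge \epsilon_j) \otimes \dlog\{a_i, a_j\}
= \sum_{i<j} (e_i \wedge e_j) \otimes \xi_{ij}.
\]
We write $\beta = \xi_{12}$. We call the $\xi_{ij}$ with $i<j$ and
$(i,j) \neq (1,2)$ the {\sl transversal forms}.

Let $\Psi$ be a finite set of linear forms on $\bigwedge^2 \Z^d$ whose
reductions modulo $p$ cut out $M$. If $L$ is a valued field and $a$ is
admissible, then
\begin{equation}\label{eqn:adm}
\psi(\pi) \in p \, \sA^2(L)^+ \ \ \ {\rm for \ all} \ \psi \in \Psi.
\end{equation}
A change of representatives does not change the $\xi_{ij}$ modulo
$p \, \sA^2(L)^+$. Hence the following two conditions depend only on $a$. They
are preserved by extensions of valued fields.
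\begin{itemize}
\item[$(A)$] Every transversal form lies in $p \, \sA^2(L)^+$.
\item[$(B)$] Modulo $p \, \sA^2(L)^+$, the form $\beta$ is an $\sO_L$-linear
combination of the transversal forms.
\end{itemize}

\begin{prop}\label{prop:dichotomy}
An admissible class over a valued field satisfies $(A)$ or $(B)$.
\end{prop}
\begin{proof}
Let $\kappa$ be the residue field of $L$, and denote reduction to $\kappa$ by
a bar. Choose a finitely generated submodule $\sN \subset \sA^1(L)^+$ which
contains the $\dlog a_i$, and is so large that
$\psi(\pi) \in p \bigwedge^2 \sN$ for all $\psi \in \Psi$. Being torsion-free
over a valuation ring, $\sN$ is free, and $\bigwedge^2 \sN$ embeds in
$\sA^2(L)$. By the theory of elementary divisors, we can write
\[
\xi = \sum_{k=1}^n \mu_k \, v_k \otimes \theta_k, \ \ \
1 \ge |\mu_1| \ge \cdots \ge |\mu_n| > 0,
\]
where the $v_k$ are part of a basis of $\sO_L^d$ and the $\theta_k$ are part
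of a basis of $\sN$. Put $\mu_k = 0$ for $k > n$. Then
$\pi = \sum_{k<l} \mu_k \mu_l \, (v_k \wedge v_l) \otimes
(\theta_k \wedge \theta_l)$, and therefore
\begin{equation}\label{eqn:pairs}
\mu_k \mu_l \, \psi(v_k \wedge v_l) \in p \, \sO_L \ \ \
{\rm for} \ \psi \in \Psi.
\end{equation}

If $|\mu_1 \mu_2| \le |p|$, both conditions hold. Otherwise, let $j \ge 2$ be
the largest index with $|\mu_1 \mu_j| > |p|$. Let $S \subset V_\kappa$ be the
span of $\ov{v}_1, \ldots, \ov{v}_j$. By \eqref{eqn:pairs}, we have
$\ov{v}_1 \wedge S \subset M_\kappa$.

Suppose that $\ov{v}_1 \notin W_\kappa$. Then $S \cap W_\kappa = 0$ by $(W1)$,
so $e_1, e_2, v_1, \ldots, v_j$ is part of a basis of $\sO_L^d$. Choose a
linear form $\lambda$ on $\sO_L^d$ which takes the value one on $e_1$ and kills
$e_2, v_1, \ldots, v_j$. Then $\lambda(\xi) \in \mu_{j+1} \sN$ and
$\xi_2 \in \mu_1 \sN$. Hence
\begin{equation}\label{eqn:lambda}
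\lambda(\xi) \wedge \xi_2 = \beta - \sum_{i \ge 3} \lambda(e_i) \, \xi_{2i}
\end{equation}
lies in $p \, \sA^2(L)^+$. This is $(B)$.

Suppose now that $\ov{v}_1 \in W_\kappa$. By $(W1)$, we have $S = W_\kappa$ and
$j = 2$. So
\[
\pi \equiv \mu_1 \mu_2 \, (v_1 \wedge v_2) \otimes (\theta_1 \wedge \theta_2)
\pmod p.
\]
Up to a unit, $v_1 \wedge v_2$ equals $(e_1 + x_1) \wedge (e_2 + x_2)$, where
the $x_i$ lie in the span of $e_3, \ldots, e_d$ and $\ov{x}_i = 0$. If
$x_1 = x_2 = 0$, we get $(A)$. Otherwise, write $x_i = \delta y_i$ with
$|\delta| < 1$, with $y_i \in \sO_L^d$, and with $\ov{y}_1, \ov{y}_2$ not both
zero. By $(W2)$, there is $\psi \in \Psi$ such that
$\psi(y_1 \wedge e_2 + e_1 \wedge y_2)$ is a unit. Also
$\psi(e_1 \wedge e_2) \in p\,\sO$ by $(W0)$. Now \eqref{eqn:pairs} gives
$|\mu_1 \mu_2 \delta| \le |p|$, and $(A)$ follows.
\end{proof}

\subsection{The invariant}
Let $E$ be a complete valued field with a pair $\bD = (D_1, D_2)$ of integral
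derivations. Every finite extension of $E$ is a valued field in a unique way.

\begin{defn}\label{defn:I}
Let $a$ be an admissible class over a finite extension $E'$ of $E$. We define
$I(a) \in \sO_E/p$ by
\[
I(a) = \begin{cases}
\Tr_{E'/E} \langle \beta, \bD \rangle & \text{if $a$ satisfies $(A)$,} \\
0 & \text{if $a$ satisfies $(B)$.}
\end{cases}
\]
\end{defn}

By Proposition~\ref{prop:trace}, the trace lies in $\sO_E$ and is independent
of the representatives modulo $p$. If both conditions hold, then
$\beta \in p \, \sA^2(E')^+$, and the same proposition shows that the two
values agree. Since each condition is preserved by a finite extension
$E''/E'$, we have
\begin{equation}\label{eqn:degree}
I(a_{E''}) = [E'':E'] \, I(a).
\end{equation}

\section{The reciprocity law}\label{section:rec}
We keep the data $V, M, W, E$ and $\bD$ of the last section. Let $C$ be a
curve over $E$ with function field $L$, and let $a$ be an admissible class
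over $L$. We show that the values of $I$ at the closed points of $C$ satisfy
relation $(ii)$ of Definition~\ref{defn:B}.

The class $a$ is unramified at a closed point $x$ if and only if it has
representatives which are units at $x$. Their values then define a class
$a(x)$ over $E(x)$. It is admissible, as one sees by applying a
specialization map $K_2(L) \to K_2(E(x))$.

Let $C^{\rm an}$ be the Berkovich analytification of $C$ \cite{Berkovich}. It
is a compact Hausdorff space. Its points are the closed points of $C$ and the
absolute values $y$ on $L$ which extend that of $E$. We call the latter
{\sl generic points}. For $g \in L$, the function
$|g| : C^{\rm an} \to [0, \infty]$ is continuous. We need the following result
of Fresnel and Matignon.

\begin{thm}[{\cite[Th\'eor\`emes 1 and 2]{FM}}]\label{thm:FM}
Let $Y \neq C^{\rm an}$ be a non-empty finite union of strictly affinoid
domains of $C^{\rm an}$. Then $Y$ is affinoid, and $Y = \{|\phi| \le 1\}$ for
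some $\phi \in L$.
\end{thm}

Fix a real number $\gamma > 1$. We consider the following conditions on a
generic point $y$, in which $\nu$ runs over the transversal forms.
\begin{itemize}
\item[$(A_\gamma)$] $\|\nu\|_y < \gamma |p|$ for all $\nu$.
\item[$(B_\gamma)$] There are $c_\nu \in L$ with $|c_\nu|_y < \gamma$ and
$\|\beta - \sum_\nu c_\nu \nu\|_y < \gamma |p|$.
\end{itemize}
They do not depend on the representatives of $a$. Together, they imply
\begin{equation}\label{eqn:overlap}
\|\beta\|_y < \gamma^2 |p|.
\end{equation}
Let $O_A$ be the set of points of $C^{\rm an}$ which have a neighborhood whose
generic points all satisfy $(A_\gamma)$. Define $O_B$ in the same way. Both
sets are open.

\begin{lem}\label{lem:cover}
$(i)$ Every generic point lies in $O_A \cup O_B$. \\
$(ii)$ Let $a$ be unramified at a closed point $x$. If $a(x)$ satisfies $(A)$,
then $x \in O_A$. If it satisfies $(B)$, then $x \in O_B$. \\
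$(iii)$ If $a$ is ramified at a closed point $x$, then $x \in O_B$. \\
In particular, $C^{\rm an} = O_A \cup O_B$.
\end{lem}
\begin{proof}
By Proposition~\ref{prop:dichotomy}, a generic point $y$ satisfies
$(A_\gamma)$ or $(B_\gamma)$. After choosing presentations of the forms, either
condition follows from finitely many strict upper bounds on numbers $|g|_y$.
These bounds persist near $y$. This proves $(i)$.

For $(ii)$, let $\omega$ be a K\"ahler $2$-form of $\sO_{C,x}$ over $\C$, with
image $\omega(x)$ in $\sA^2(E(x))$. We claim that if $\|\omega(x)\| < c$, then
$\|\omega\|_y < c$ for all generic points $y$ near $x$. Choose a presentation
of $\omega(x)$ with coefficients of absolute value less than $c$, and lift it
to the local ring. The lifted coefficients obey the same bound near $x$. The
difference from $\omega$ has the form $t\omega' + dt \wedge \omega''$, where $t$
is a uniformizer and $\omega', \omega''$ are forms of $\sO_{C,x}$. The
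differentials of a local ring are generated by the $\dlog$ of its units. So
the difference is a sum of terms $t g \dlog \sigma$ with $g \in \sO_{C,x}$. Since
$|tg|$ tends to zero at $x$, the claim follows.

Now choose representatives which are units at $x$. In case $(A)$, apply the
claim to the transversal forms. In case $(B)$, lift the coefficients to
elements $c_\nu \in \sO_{C,x}$ and apply it to $\beta - \sum c_\nu \nu$. This
proves $(ii)$.

For $(iii)$, write $a = n \otimes t + u$, where $0 \neq n \in V$ and $u$ is
represented by units. Put $Z = \{v \in V : v \wedge n \in M\}$. We have
$n \notin W$ by $(W0)$, and hence $Z_{\Fb} \cap W = 0$ by $(W1)$. Taking the
residue at $x$ in the definition of admissibility, and using that $-1$ is a
$p$-th power, we get $u(x) \wedge n \in M \otimes E(x)^\times/p$. That is,
$u(x) \in Z \otimes E(x)^\times/p$. Since also $n \in Z$, we can choose the
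representatives so that
\[
\xi = \sum_k z_k \otimes \dlog b_k + \sum_i \epsilon_i \otimes \dlog w_i,
\]
where $z_k \in \Z^d$ reduces into $Z$, $b_k \in L^\times$, and
$w_i \in \sO_{C,x}$ has value one at $x$.

As $Z_{\Fb} \cap W = 0$, there is a linear form $\lambda$ on $\sO^d$ with
$\lambda(e_1) = 1$, $\lambda(e_2) = 0$ and $\lambda(z_k) \in p\,\sO$ for all $k$.
For $w \neq 1$, one has $\dlog w = (1 - w^{-1}) \dlog(w-1)$. Hence
$\|\lambda(\xi)\|_y \le |p|$ for $y$ near $x$. The identity \eqref{eqn:lambda}
now gives $(B_\gamma)$.
\end{proof}

\begin{thm}\label{thm:rec}
For every $f \in L^\times$, one has
\[
\sum_x v_x(f) \, I(a(x)) = 0 \ \ \ {\rm in} \ \sO_E/p,
\]
where $x$ runs over the closed points at which $a$ is unramified.
\end{thm}
\begin{proof}
Fix representatives $a_i$ and put $\omega = \beta \wedge \dlog f$. Let $S$ be
the set of zeros and poles of $f$ and of the $a_i$. By Lemma~\ref{lem:res}, the
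poles of $c(\omega)$ lie in $S$. Let $S_1$ be the set of $x \in S$ such that
$a$ is unramified at $x$ and $a(x)$ does not satisfy $(B)$. Only the points of
$S_1$ contribute to the sum in the theorem.

Let $x \in S_1$, and write $a_i = t^{p m_i} u_i$ with $u_i$ a unit at $x$. Then
\[
\partial_x \{a_i, a_j, f\} \equiv v_x(f) \{u_i(x), u_j(x)\} \pmod p.
\]
The form $\beta$ is an $\sO$-linear combination of the $\dlog\{a_i, a_j\}$, and
$a(x)$ satisfies $(A)$. So Lemma~\ref{lem:res} and \eqref{eqn:symbol} give
$\res_x c(\omega) \equiv v_x(f) I(a(x))$ modulo $p\,\sO_E$. It remains to show
that
\begin{equation}\label{eqn:goal}
\Big| \sum_{x \in S_1} \res_x c(\omega) \Big| \le |p|.
\end{equation}
This is trivial if $S_1$ is empty, and follows from the residue theorem if
$S_1 = S$. We exclude these cases.

Fix $\gamma > 1$ and put
\[
Z_1 = S_1 \cup (C^{\rm an} - O_B), \ \ \ \
Z_2 = (S - S_1) \cup (C^{\rm an} - O_A).
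\]
Lemma~\ref{lem:cover} shows that $S_1 \subset O_A$, that $S - S_1 \subset O_B$,
and that $O_A$ and $O_B$ cover $C^{\rm an}$. So $Z_1$ and $Z_2$ are disjoint
non-empty compact sets. Cover $Z_1$ by finitely many strictly affinoid domains
which do not meet $Z_2$. Theorem~\ref{thm:FM} gives $\phi \in L$ with
$|\phi| \le 1$ on $Z_1$ and $|\phi| > 1$ on $Z_2$. Such a function is
transcendental over $E$. By compactness, there is $s > 1$ with $|\phi| > s$ on
$Z_2$.

The points of $S$ with $|\phi| < s$ are exactly those of $S_1$. A generic point
$y$ with $|\phi|_y = s$ lies in neither $Z_1$ nor $Z_2$, and hence lies in
$O_A \cap O_B$. By \eqref{eqn:overlap}, it satisfies
$\|\omega\|_y < \gamma^2 |p|$. Corollary~\ref{cor:disc} bounds the left side of
\eqref{eqn:goal} by $\gamma^2 |p|$. Since $\gamma > 1$ was arbitrary, the
theorem follows.
\end{proof}

Combining this with Lemma~\ref{lem:lift} and \eqref{eqn:degree}, we get the
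following.

\begin{cor}\label{cor:hom}
Evaluating $I$ on the underlying $V$-torsor defines a homomorphism
$I : \sB_E(P(V,M)) \to \sO_E/p$.
\end{cor}

\section{Computations}\label{section:comp}
In this section, we construct a torsor on which the invariant is non-zero, and
then the groups which appear in the main results.

\subsection{A torsor on an abelian surface}\label{subsection:surface}
Let $K$ be an imaginary quadratic field in which $p$ is inert, with ring of
integers $\mathfrak{o}$. Let $J$ be a complex elliptic curve with complex
multiplication by $\mathfrak{o}$. It has good reduction over $\sO$. The generic
point of the special fiber defines an absolute value on $\C(J)$. Let $D$ be an
invariant vector field which generates the Lie algebra of the smooth model. It
preserves the local ring of this generic point, and every non-zero function is
a constant times a unit of that ring. Hence $D$ is integral.

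For $0 \neq T \in J[p]$, let $f_T$ be a function with divisor $p(T) - p(0)$.
The next lemma is a form of the known bound on the cokernel of the Hodge--Tate
map ({\sl cf.} \cite{Fargues}). We include a direct proof.

\begin{lem}\label{lem:HT}
One has $|Df_T/f_T| \ge |p|^{p/(p^2-1)}$.
\end{lem}
\begin{proof}
The $\mathfrak{o}$-module $J[p]$ is simple, and its reduction has at most $p$
points. So the reduction of $J$ is supersingular. The ring
$\mathfrak{o} \otimes \Z_p$ acts on the formal group, and its subgroup
$\mu_{p^2-1}$ acts faithfully on the tangent space. By averaging, we choose a
parameter $z$ on which this subgroup acts linearly. Then
\[
[p](z) = pz + bz^{p^2} + \cdots,
\]
with all exponents congruent to one modulo $p^2-1$. The coefficient $b$ is a
unit because the height is two. Put $\rho = |p|^{1/(p^2-1)}$, and let $\Delta$ be
the disc $|z| \le \rho$. It follows that $J[p] \subset \Delta$ and that
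$|[p](z)| \le |p|\rho$ on $\Delta$.

Write $f = f_T$ and $h = Df/f$. Choose $x \in J(\C)$ with non-zero reduction.
Then $px$ has non-zero reduction as well, so $h$ has no pole in the residue
disc of $px$. Parametrizing this disc by $w \mapsto px + w$, we get
\[
df/f = \sum_{n \ge 1} c_n w^{n-1} dw \ \ \ {\rm with} \ |c_n| \le |h|.
\]
Put $\Phi(w) = \sum_n c_n w^n/n$. For $|w| \le |p|$, we have
$|\Phi(w)| \le |h| \, |w|$. Hence $|\Phi([p](z))/p| \le |h| \rho$ on $\Delta$.

Suppose that the lemma fails. Then $|h|\rho < |p|^{1/(p-1)}$, so
$\exp(\Phi([p](z))/p)$ is analytic on $\Delta$. Its $p$-th power is
$f(px + [p](z))/f(px)$. Let $g \in \C(J)$ satisfy $g^p = f \circ [p]$. Comparing
$p$-th powers and values at $z = 0$, we find
\[
g(x+z)/g(x) = \exp(\Phi([p](z))/p) \ \ \ {\rm on} \ \Delta.
\]
Thus $g(x + T')/g(x) = 1$ for all $T' \in J[p]$. But this quotient is the Weil
pairing of $T'$ and $T$, which is non-degenerate.
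\end{proof}

Let $A = J \times J$ and $F = \C(A)$. Let $E$ be the completion of $F$ at the
generic point of the special fiber of $A$. The vector field $D$ on the two
factors gives a pair $\bD = (D_1, D_2)$ of integral derivations of $E$.

The space $V_0 = H_1(A, \F_p)$ has dimension two over the field
$\mathfrak{o}/p \cong \F_{p^2}$. So $V_0 \otimes \Fb = W_0 \oplus W_1$ is the sum of
two eigenspaces of dimension two, which are exchanged by Frobenius. Let
$M_0 \subset \bigwedge^2 V_0$ be the subspace with
\[
M_0 \otimes \Fb = {\textstyle\bigwedge^2} W_0 \oplus
{\textstyle\bigwedge^2} W_1.
\]
Let $a_0 \in V_0 \otimes F^\times/p$ be the class of the $V_0$-cover
$[p] : A \to A$. If $T, T'$ is a basis of $J[p]$, then the pull-backs of $f_T$
and $f_{T'}$ from the two factors represent $a_0$ in a suitable basis of
$V_0$. Let $\xi$ and $\pi$ be formed from these representatives, and let
$\kappa$ be the residue field of $E$.

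\begin{prop}\label{prop:test}
The class $a_0$ is admissible for $(V_0, M_0)$. Moreover,
\[
\langle \pi, \bD \rangle = \mu \, v_1 \wedge v_2,
\]
where $|\mu| > |p|$ and the vectors $v_1, v_2 \in \sO_E^4$ reduce to a basis of
$(W_0)_\kappa$ or of $(W_1)_\kappa$.
\end{prop}
\begin{proof}
The annihilator of $M_0$ in $H^2(A, \Fb)$ is $W_0^* \otimes W_1^*$. Choose
$\alpha \in \mathfrak{o}$ whose residue modulo $p$ is not in $\F_p$. This
annihilator is spanned by the pull-backs of the class of a point of $J$ under
the four maps $x_1$, $x_2$, $x_1 + x_2$ and $x_1 + \alpha x_2$. These are divisor
classes, and so they vanish in $H^2(F, \F_p)$. By the Merkurjev--Suslin
theorem, $a_0$ is admissible.

The vector $\langle \xi, D_1 \rangle$ has the entries $Df_T/f_T$ and
$Df_{T'}/f_{T'}$ on the first factor, followed by two zeros. The vector
$\langle \xi, D_2 \rangle$ is similar, with the zeros first. Write
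$\langle \xi, D_j \rangle = \mu_j v_j$, with $v_j \in \sO_E^4$ and
$\ov{v}_j \neq 0$. Then $\ov{v}_1$ and $\ov{v}_2$ are independent, and
$\langle \pi, \bD \rangle = \mu_1 \mu_2 \, v_1 \wedge v_2$. By
Lemma~\ref{lem:HT},
\[
|\mu_1 \mu_2| \ge |p|^{2p/(p^2-1)} > |p|,
\]
because $p \ge 3$. It follows from \eqref{eqn:adm} and \eqref{eqn:eval} that
$\ov{v}_1 \wedge \ov{v}_2 \in (M_0)_\kappa$. A decomposable element of
$(M_0)_\kappa$ lies in one of its two summands.
\end{proof}

We number the eigenspaces so that the plane in Proposition~\ref{prop:test} is
$W_0$. Using Lemma~\ref{lem:lift}, we also fix a lift $\tau_0$ of $a_0$ to a
$P(V_0, M_0)$-torsor over $F$.

\subsection{The groups $G_q$}\label{subsection:groups}
Let $q = p^m$ and $H = \F_q^\times \subset \Fb^\times$. Regard
$R = \F_q^{\, 2p}$ as an $\F_p$-vector space, with the action
\[
h \cdot (x_1, x_2, \ldots, x_{2p}) = (h x_1, h^2 x_2, \ldots, h^{2p} x_{2p}).
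\]
Put $r = (1, \ldots, 1) \in R$ and $V = V_0 \otimes_{\F_p} R$. For $h \in H$, let
$\iota_h : V_0 \to V$ be the map $v \mapsto v \otimes hr$. Let
$M \subset \bigwedge^2 V$ be the sum of the images of $M_0$ under all the
$\iota_h$. It is stable under $H$. We define
\[
P_q = P(V,M), \ \ \ \ G_q = P_q \rtimes H.
\]
The map $\iota_1$ induces a homomorphism $P(V_0, M_0) \to P_q$.

For a field $\kappa \supset \Fb$, the space $R_\kappa$ has coordinates indexed by
the pairs $(b,i)$, with $1 \le b \le 2p$ and $i \in \Z/m$. The coordinate
$(b,i)$ takes the value $x_b^{p^i}$ on $R$. Thus all coordinates of $r$ are
equal to one, and $h$ multiplies the coordinate $(b,i)$ by $h^{bp^i}$. We call
$bp^i \in \Z/(q-1)$ the {\sl weight} of $(b,i)$.

\begin{prop}\label{prop:isolated}
The subspace $W = W_0 \otimes r$ is an isolated plane for $(V,M)$.
\end{prop}
\begin{proof}
Condition $(W0)$ holds by the definition of $M$, and because Frobenius carries
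$W$ to $W_1 \otimes r$.

Let $e, e'$ be any basis of $(W_0)_\kappa$, and let $e'', e'''$ be a basis of
$(W_1)_\kappa$. Then $V_\kappa$ is a sum of four copies of $R_\kappa$. So
$\bigwedge^2 V_\kappa$ is a sum of four copies of $\bigwedge^2 R_\kappa$ and six
copies of $R_\kappa \otimes R_\kappa$. Let $Q \subset R_\kappa \otimes R_\kappa$ be
the span of the tensors $hr \otimes hr$. Then $M_\kappa$ is the sum of the two
copies of $Q$ in the summands indexed by $(e,e')$ and $(e'',e''')$. Regard an
element of $Q$ as a matrix. Each entry depends only on the sum of the weights
of its two indices. In particular, the matrix is symmetric.

For $(W1)$, we may choose the basis so that $w = e \otimes r$. Let
$x, x', x'', x''' \in R_\kappa$ be the components of $v$. Those of $w \wedge v$
are $r \wedge x$, $r \otimes x'$, $r \otimes x''$ and $r \otimes x'''$. If
$w \wedge v \in M_\kappa$, then $r \otimes x'$ is symmetric and the other three
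vanish. So $x, x' \in \kappa r$ and $x'' = x''' = 0$.

For $(W2)$, we may take $w_1 = e \otimes r$ and $w_2 = e' \otimes r$. Look first
at the summands other than $(e,e')$. They show that, modulo $W_\kappa$, we have
$x_1 = e \otimes x$ and $x_2 = e' \otimes x'$ for some $x, x' \in R_\kappa$. The
remaining condition is $x \otimes r + r \otimes x' \in Q$. By symmetry,
$x - x' \in \kappa r$, so we may assume that $x' = x$. Then
$x(b,i) + x(b',i')$ depends only on $bp^i + b'p^{i'}$. In particular,
\[
x(b-1,i) + x(b+1,i) = 2 \, x(b,i),
\]
so that $x(b,i) = c_i + b \lambda_i$ for some $c_i, \lambda_i \in \kappa$.

The indices $(p,i)$ and $(1,i+1)$ have the same weight, and so do $(2p,i)$ and
$(2,i+1)$. The value of $x$ depends only on the weight. Since $p = 0$ in
$\kappa$, we get
\[
c_i = c_{i+1} + \lambda_{i+1} = c_{i+1} + 2\lambda_{i+1}.
\]
So the $\lambda_i$ vanish and the $c_i$ are all equal. That is,
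$x \in \kappa r$.
\end{proof}

\begin{prop}\label{prop:weights}
One has $H^n(G_q, \F_p) = 0$ for $0 < n < m/6$.
\end{prop}
\begin{proof}
Since $|H|$ is prime to $p$, we have $H^n(G_q, \F_p) = H^n(P_q, \F_p)^H$. The
spectral sequence of the central extension $P_q$ starts from the tensor product
of the exterior and symmetric algebras on $V^*$ and on $(\bigwedge^2 V/M)^*$.
So for $n > 0$, each character of $H$ in $H^n(P_q, \Fb)$ has the form
$h \mapsto h^{-w}$, where $w$ is a non-empty sum of at most $2n$ weights $bp^i$.
Thus $w$ is a non-empty sum of at most $4pn$ terms $p^i$, with $0 \le i < m$.

Suppose that $q-1$ divides $w$. Whenever $p$ terms are equal to $p^i$, replace
them by the single term $p^{i+1}$, reading $p^m$ as one. This does not change
$w$ modulo $q-1$. We end with the base $p$ expansion of a number between $1$
and $q-1$. This number must be $q-1$, which has $m(p-1)$ terms. Hence
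$4pn \ge m(p-1)$, and so $n \ge m/6$.
\end{proof}

\begin{prop}\label{prop:nonzero}
Let $\tau$ be the $G_q$-torsor over $F$ induced from $\tau_0$. Then
$[\tau] - [1]$ is non-zero in $\sB_F(G_q)/p$.
\end{prop}
\begin{proof}
Extension of scalars, Lemma~\ref{lem:transfer} and Corollary~\ref{cor:hom}, for
the plane of Proposition~\ref{prop:isolated}, give homomorphisms
\[
\sB_F(G_q) \to \sB_E(G_q) \to \sB_E(P_q) \xrightarrow{I} \sO_E/p.
\]
The composite kills $[1]$, and takes $[\tau]$ to $\sum_{h \in H} I(\iota_h a_0)$.

Lift $\iota_h$ to an integer matrix, and use it to form representatives of
$\iota_h a_0$ from those of $a_0$. By Proposition~\ref{prop:test}, the value on
$\bD$ of the resulting form $\pi$ is $\mu \, v_1 \wedge v_2$. Here $|\mu| > |p|$,
and $\ov{v}_1, \ov{v}_2$ is now a basis of $(W_0)_\kappa \otimes hr$.

If $h = 1$, this plane is $W_\kappa$. So $|\langle \beta, \bD \rangle| = |\mu|$,
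while $|\langle \nu, \bD \rangle| < |\mu|$ for every transversal form $\nu$. By
\eqref{eqn:eval}, condition $(B)$ fails. Hence $(A)$ holds, and
$I(\iota_1 a_0) = \langle \beta, \bD \rangle$ is non-zero in $\sO_E/p$.

If $h \neq 1$, the coordinates $h$ and $h^2$ of $hr$ are different. So the plane
is not $W_\kappa$, and $|\langle \nu, \bD \rangle| = |\mu|$ for some transversal
form $\nu$. Hence $(A)$ fails, $(B)$ holds, and $I(\iota_h a_0) = 0$.

The sum is therefore non-zero, and it lies in a group killed by $p$.
\end{proof}

\section{Comparison with complex cobordism and other theories}
\label{section:main}
We now prove the main results. The surface $A$ and its function field $F$ are
those of Subsection~\ref{subsection:surface}. They were chosen in terms of $p$
alone. Recall that a normalized cohomological invariant of $G$ is a natural
transformation $H^1(-,G) \to H^n(-, \Z/l)$ on the extensions of $\C$ which
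kills the trivial torsor \cite{GMS}.

\begin{thm}\label{thm:finite}
Let $N \ge 2$, and let $G = G_q$ with $q = p^m$ and $m > 6N$. Let $U \subset X$ be
attached to any faithful representation of $G$, and let $\tau$ be the torsor of
Proposition~\ref{prop:nonzero}. \\
$(i)$ One has $H^n(G, \F_p) = 0$ for $0 < n \le N$, and
$\wt{MU}_n(BG)_{(p)} = 0$ for $n \le N$. \\
$(ii)$ Let $u \in U(F)$ be a point with $\tau_u = \tau$, and let $u_0 \in U(\C)$.
Then $[u] - [u_0]$ is non-zero in $\Omega_0(X_F)/p = CH_0(X_F)/p$. \\
$(iii)$ The torsor $\tau$ extends to a dense open subset $S \subset A$ such that
the classifying map $S(\C) \to BG$ is stably null-homotopic. \\
$(iv)$ Every normalized cohomological invariant of $G$ vanishes on $\tau$.
\end{thm}
\begin{proof}
The first assertion of $(i)$ is Proposition~\ref{prop:weights}. It implies that
the spectrum $(\Sigma^\infty BG)_{(p)}$ is $N$-connected, which gives the second.
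Part $(ii)$ follows from Lemma~\ref{lem:CH} and Proposition~\ref{prop:nonzero}.

For $(iii)$, choose an affine open subset $S$ to which $\tau_0$ extends. The
classifying map factors through $BP_q$. The spectrum $\Sigma^\infty BG$ is the
wedge of its localizations at the primes dividing $|G|$, and the map from
$\Sigma^\infty BP_q$ factors through the summand at $p$. This summand is
$2$-connected, whereas the smooth affine surface $S(\C)$ has the homotopy type
of a two-dimensional complex.

For $(iv)$, we may assume that $l$ is a prime power. If $l$ is prime to $p$, we
use that $\tau$ is split by an extension of $p$-power degree, and that
restriction to this extension is injective on $H^n(-, \Z/l)$.

Let $l$ be a power of $p$. For $n > 2$, the group $H^n(F, \Z/l)$ is zero. In
general, an invariant is determined by its value on the torsor over $\C(U)$, and
this value is unramified on $U$ \cite[Part~I, \S\S 11--12]{GMS}. For $n = 0$ it
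is constant, and hence zero. For $n = 1, 2$, it comes from $H^n(U, \Z/l)$ by
purity. We may use here a representation whose non-free locus has codimension
at least three. Then $H^n(U, \Z/l) = H^n(G, \Z/l)$, which vanishes by $(i)$.
\end{proof}

\begin{cor}\label{cor:growth}
For $G$ as in Theorem~\ref{thm:finite}, the variety $X$ has no decomposition of
the diagonal with $\F_p$-coefficients, and it is not stably rational. There is a
finitely generated extension $F'$ of $\C$ for which the maps
\[
\Omega^*(BG)/p \to \Omega^*(BG_{F'})/p, \ \ \ \
CH^*(BG)/p \to CH^*(BG_{F'})/p
\]
are not surjective.
\end{cor}
\begin{proof}
A decomposition of the diagonal, or stable rationality, would make the degree
map $CH_0(X_F)/p \to \F_p$ injective. This contradicts
Theorem~\ref{thm:finite}$(ii)$. By \cite[Theorem~2.1 and Corollary~2.2]{Totaro2},
the degree map would also be injective if $CH^*(U)/p \to CH^*(U_{F'})/p$ were
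surjective for every finitely generated $F'$. The last assertion now follows
from \eqref{eqn:surj}.
\end{proof}

An inclusion $\F_q \subset \F_{q'}$ induces compatible maps on $H$, $R$, $V$ and
$M$, and these preserve $r$. We thus get homomorphisms $G_q \to G_{q'}$ which are
compatible with the maps from $P(V_0, M_0)$. Put
\[
\Gamma = {\underset{q}\varinjlim} \ G_q.
\]
This is a countable, locally finite and solvable group. It is an extension of
$\Fb^\times$ by a group of class at most two and exponent $p$.

Let $B_{\text{\'et}}\Gamma$ be the colimit of the \'etale classifying spaces of the
$G_q$ over $\C$ \cite[\S 4]{MV}, pointed by the trivial torsor. We write
$\wt{M}(B_{\text{\'et}}\Gamma)$ for its reduced motive in Voevodsky's category
$DM(\C, \F_p)$.

\begin{thm}\label{thm:acyclic}
The group $\Gamma$ has the following properties. \\
$(i)$ $H_n(\Gamma, \Z_{(p)}) = 0$ for all $n > 0$. Hence
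$MU_{(p)} \wedge B\Gamma = 0$. \\
$(ii)$ The torsor $\tau$ induced from $\tau_0$ gives a non-zero element
$[\tau] - [1]$ of $\sB_F(\Gamma)/p$. \\
$(iii)$ $\wt{M}(B_{\text{\'et}}\Gamma) \neq 0$. Hence
$MGL_{(p)} \wedge B_{\text{\'et}}\Gamma \neq 0$.
\end{thm}
\begin{proof}
Homology and $\sB_F(-)$ commute with filtered colimits. So $(i)$ and $(ii)$
follow from Propositions~\ref{prop:weights} and \ref{prop:nonzero}.

For a finite group $G$, the space $B_{\text{\'et}}G$ is $\A^1$-equivalent to the
colimit of the varieties $U$ attached to the multiples of a faithful
representation \cite[\S 4.2]{MV}. The unit of $DM(F, \F_p)$ is compact, and
$\Hom(\F_p, M(U_F))$ is the zeroth Suslin homology of $U_F$ modulo $p$
\cite[Lectures~7 and 14]{MVW}. The latter group maps to $CH_0(X_F)/p$. So
Lemma~\ref{lem:CH} gives a homomorphism
\[
\Hom_{DM(F, \F_p)}\left(\F_p, M(B_{\text{\'et}}G)_F\right) \to \sB_F(G)/p
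\]
which takes the morphism defined by a torsor to the class of that torsor.

Suppose that $\wt{M}(B_{\text{\'et}}\Gamma) = 0$. Then $\tau$ and the trivial torsor
define the same morphism $\F_p \to M(B_{\text{\'et}}\Gamma)_F$. By compactness, they
already define the same morphism to $M(B_{\text{\'et}}G_q)_F$ for some $q$. This
contradicts Proposition~\ref{prop:nonzero}. The last assertion follows because
the mod $p$ motivic cohomology spectrum is a module over $MGL_{(p)}$.
\end{proof}

\begin{remk}\label{remk:open}
Theorem~\ref{thm:acyclic} does not decide Totaro's conjecture for algebraic
groups with even cobordism. The group $\Gamma$ is not algebraic, and the class we
detect is a zero-cycle over $F$, not an element of a Chow ring over $\C$. For the
finite groups $G_q$, Proposition~\ref{prop:weights} controls only a finite range
of degrees, and we do not claim that $MU^*(BG_q)_{(p)}$ is even. We have also left
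out the prime $2$, for which the bound of Lemma~\ref{lem:HT} is too weak to give
Proposition~\ref{prop:test}.
\end{remk}

\end{document}
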